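\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\e}{{\bf e}}
\newcommand{\one}{{\bf 1}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\Large\bf Periodically repeated solitons}\\[1mm]
{\Large\bf and}\\[1mm]
{\Large\bf a smooth counterexample to Deift's conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3mm}
\begin{quotation}\small
{\sc Abstract.}
Smooth periodic solutions of the KdV equation are almost periodic in time.
We show that this fails for every non-cyclic group of spatial frequencies.
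The initial data are real analytic and almost periodic, with purely
absolutely continuous spectrum. The solutions are bounded with all their
derivatives and oscillate forever, yet have no nonzero time frequency.
\end{quotation}

\section{Introduction}\label{sec:intro}

The Korteweg--de Vries (KdV) equation
\begin{equation}\label{eq:kdv}
u_t+6uu_x+u_{xxx}=0
\end{equation}
on a circle is a linear flow on tori, and its smooth solutions are almost
periodic in time \cite{MT}. Deift \cite[Problem 1]{D1,D2} conjectured that
almost periodicity in time persists when the initial data are only almost
periodic in space.

The conjecture holds for limit periodic data with very fast periodic
approximation \cite{E}, and for small quasi-periodic data that are analytic
on the torus and have Diophantine frequencies \cite{BDGL}. It also holds for
reflectionless data whose spectrum is sufficiently thick \cite{BDGL,EVY}.
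Damanik, Luki\'c, Volberg and Yuditskii \cite{DLVY} proposed a program for
finding a reflectionless counterexample. Chapouto, Killip and Vi\c{s}an
\cite{CKV} then disproved the conjecture for rough data, by a bounded
solution that develops discontinuities and so ceases to be almost periodic
in $x$. To our knowledge the problem has remained open for smooth data, and
also for reflectionless data.

In this paper we give a negative answer in both classes at once. For any
dense subgroup $\M\subset\R$ we construct a smooth bounded solution that is
real analytic and almost periodic in $x$, with frequencies in $\M$. Its
Schr\"odinger operator is reflectionless and has purely absolutely
continuous spectrum. Nevertheless there are constants $\bar u$ and
$\sigma>0$ such that
\begin{equation}\label{eq:goal}
\frac1T\int_0^T\bigl(u(x,t)-\bar u\bigr)e^{-i\lambda t}dt\longrightarrow0,
\qquad
\frac1T\int_0^T\bigl(u(x,t)-\bar u\bigr)^2dt\longrightarrow\sigma^2
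\end{equation}
as $T\to\infty$, for all real $x$ and $\lambda$. This excludes almost
periodicity in time even in the sense of Besicovitch. Every subgroup of $\R$
is cyclic or dense, so periodicity is the only condition on the group of
spatial frequencies that forces almost periodicity in time.

The construction is guided by an idea of Kuniba and Sakamoto \cite{KS}.
They solved the periodic box-ball system by placing copies of one cell side
by side on the infinite lattice. If the cell contains $N$ solitons of
distinct amplitudes, the tau function of the repeated state becomes an
ultradiscrete theta function. This is a minimum over $m\in\Z^N$, in which
$m_j$ counts the copies of the $j$th soliton that have been passed.
We use this picture to design KdV solutions. On a finite-gap background
$F(\theta)$ we repeat a long cell of $N$ shallow solitons. The ultradiscrete
limit selects the dominant terms of the resulting theta series, and the new
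solution is approximately
\begin{equation}\label{eq:idea}
F\Bigl(\theta-\sum_{j=1}^N y_j\Delta_j\Bigr).
\end{equation}
Here $y_j\in[-\frac12,\frac12]$ locates the $j$th soliton in the cell, and
$\Delta_j\approx\Delta$ is the small phase shift it gives the background.
The sum behaves differently in the two variables:
\[
\begin{array}{ccc}
&\sum_j y_j\Delta_j&\\[1mm]
\hfill\hbox{\small along } x\ \swarrow&&\searrow\ \hbox{\small along } t\hfill\\[1mm]
y_j\hbox{ equally spaced}&&y_j\hbox{ independent}\\
\hbox{size }|\Delta|&&\hbox{size }\sqrt N\,|\Delta|.
\end{array}
\]
Thus for small $\Delta$ and large $N$ the initial datum hardly changes,
while its time frequencies split into many weak ones. We iterate this step.

Iterations of this kind go back to Anosov and Katok \cite{AK}, and Avila
\cite{A} used one to disprove the Kotani--Last conjecture. The degeneration
of theta functions to solitons is classical \cite{Mu,BBEIM}.

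Section \ref{sec:fg} collects what we need on finite-gap solutions, with the
standard results quoted without proof. Section \ref{sec:main} carries out the
construction and ends with the main result, theorem \ref{th:main}. Section
\ref{sec:disc} discusses its scope.

\section{Finite-gap solutions and their frequencies}\label{sec:fg}

A function of $x$ is {\em almost periodic with frequencies in $\M$} if it
is a uniform limit of finite sums $\sum c_\xi e^{2\pi i\xi x}$ with
$\xi\in\M$. A {\em potential} is a bounded continuous real function $u(x)$.
Its {\em spectrum} is that of $\partial_x^2+u$ on $L^2(\R)$, the negative of
the usual Schr\"odinger operator. It is {\em reflectionless} on a set if its
half-line Weyl functions satisfy $m_+(s+i0)=-\overline{m_-(s+i0)}$ for almost
every $s$ in that set. We use four known facts.

\begin{enumerate}
\item[(F1)] A potential that is reflectionless on an open interval has purely
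absolutely continuous spectrum there. Being reflectionless on the interval is
preserved under locally uniform limits of uniformly bounded potentials
\cite{R,HMR}.
\item[(F2)] Fix $\beta_0<\beta_1$. The potentials that are reflectionless on
$(-\infty,\beta_0)$ and have spectrum in $(-\infty,\beta_1]$ extend
holomorphically to a common strip about $\R$, where they are uniformly
bounded. On $\R$ they satisfy $|u-\beta_0|\le2(\beta_1-\beta_0)$
\cite{Ma,HMR}.
\item[(F3)] A bounded solution of (\ref{eq:kdv}) is determined by its initial
datum \cite{CKV}.
\item[(F4)] The potentials without eigenvalues form a $G_\delta$ set for the
supremum norm \cite[Theorem 1.1]{S}.
\end{enumerate}

Let $g\ge1$ and $b_0<a_1<b_1<\cdots<a_g<b_g$. Set
\[
\Sigma=(-\infty,b_0]\cup\bigcup_{i=1}^g[a_i,b_i],\qquad
R(s)=(s-b_0)\prod_{i=1}^g(s-a_i)(s-b_i).
\]
We take $\sqrt R$ holomorphic on $\C\setminus\Sigma$ and positive for
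$s>b_g$. The intervals $(b_{i-1},a_i)$ are the {\em gaps}. Let $\alpha_i$ be
a counterclockwise loop around the {\em band} $[a_i,b_i]$. There are unique
differentials $\omega_1,\ldots,\omega_g,\Omega_1,\Omega_3$ of the form
$(\hbox{real polynomial})\,ds/\sqrt R$ with
\[
\oint_{\alpha_i}\omega_j=2\pi\sqrt{-1}\,\delta_{ij},\qquad
\oint_{\alpha_i}\Omega_1=\oint_{\alpha_i}\Omega_3=0
\]
such that $\omega_j$, $\Omega_1-d(s^{1/2})$ and $\Omega_3+4d(s^{3/2})$ are
$O(s^{-3/2})\,ds$ at infinity. The functions
\begin{equation}\label{eq:pot}
V_j(s)=-\re\int_{b_0}^s\omega_j,\qquad Z_k(s)=\re\int_{b_0}^s\Omega_k
\end{equation}
are continuous on $\C$ and harmonic off $\Sigma$. They vanish on
$(-\infty,b_0]$ and are constant on each band. Put
\[
B_{ij}=2V_j(a_i),\quad U_i=2Z_1(a_i),\quad W_i=2Z_3(a_i),\quad
\rho=B^{-1}U,\quad \nu=B^{-1}W.
\]
The period matrix $B$ is symmetric and positive definite. The differentials
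\[
dp=\Omega_1+\sum_j\rho_j\omega_j=\frac{P(s)\,ds}{\sqrt R},\qquad
dq=\Omega_3+\sum_j\nu_j\omega_j=\frac{Q(s)\,ds}{\sqrt R}
\]
have zero integral over each gap. Here $\deg P=g$ and $\deg Q=g+1$. Hence $P$
has one simple zero in each gap and no other zeros. Define $\bar u$ by
$dp=\bigl(\frac12s^{-1/2}+\frac{\bar u}4s^{-3/2}+O(s^{-5/2})\bigr)ds$, and set
\begin{equation}\label{eq:F}
\vartheta_B(\theta)=\sum_{n\in\Z^g}
e^{-\frac12(n-\theta)\cdot B(n-\theta)},\qquad
F(\theta)=\bar u+2(\rho\cdot\nabla)^2\log\vartheta_B(\theta).
\end{equation}
Both functions are real analytic on the torus $\R^g/\Z^g$.

\begin{theorem}[\cite{IM}; see \cite{BBEIM,SY}]\label{th:im}
For every $\theta\in\R^g$ the function $u(x,t)=F(\theta+x\rho+t\nu)$ solves
(\ref{eq:kdv}). The potentials $F(\theta+x\rho)$ have spectrum $\Sigma$ and no
eigenvalues. They are exactly the potentials that are reflectionless on
$\Sigma$ and have spectrum contained in $\Sigma$.
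\end{theorem}

This is the Its--Matveev formula with the $a$-cycles drawn around the bands.
We have multiplied the theta series by a Gaussian, which only changes the
additive constant. We call $u$ a {\em finite-gap solution} of genus $g$. The
mean of $F$ over the torus is $\bar u$. Its variance $\sigma^2$ is positive,
because a constant potential has no gaps.

\begin{example}
Let $g=1$ and $b_0=0$, and let $[a_1,b_1]$ shrink to $\kappa^2$. Then
$U\to2\kappa$, $W\to-8\kappa^3$, and the period $L=1/\rho=B/U$ tends to
infinity. Near $x=(n+\frac12)L$ only the terms $n$ and $n+1$ of
$\vartheta_B(x/L)$ matter. They produce the soliton
$2\kappa^2\operatorname{sech}^2\kappa(x-(n+\frac12)L)$. So a narrow band is
one soliton repeated with period $L$, and $n$ counts its copies.
\end{example}

The next lemma goes back to Krichever and to Bikbaev and Kuksin \cite{BK}.
We include the short proof.

\begin{lemma}\label{lem:coord}
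The map from the $2g+1$ endpoints of $\Sigma$ to $(\rho,\nu,\bar u)$ is a
local diffeomorphism.
\end{lemma}

\begin{proof}
We first show that $P$ and $Q$ have no common zero. If $c$ were one, then
$Q-vP$ would have a multiple zero at $c$ for some $v\in\R$. This polynomial
changes sign in every gap, so it would have at least $g+2$ zeros counted with
multiplicity. But its degree is $g+1$.

Now take an infinitesimal variation of the endpoints with
$\dot\rho=\dot\nu=0$ and $\dot{\bar u}=0$. The variations of $dp$ and $dq$ at
fixed $s$ are odd differentials on the curve $w^2=R(s)$. They have no periods
and no residues, and their only poles are at most double, at the endpoints.
At infinity they are $O(s^{-5/2})ds$ and $O(s^{-3/2})ds$. They therefore equal
$d(X/\sqrt R)$ and $d(Y/\sqrt R)$ for polynomials with $\deg X\le g-1$ and
$\deg Y\le g$. Comparing poles at an endpoint $e$ gives
\[
X(e)=-\dot e\,P(e),\qquad Y(e)=-\dot e\,Q(e).
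\]
Thus $XQ-YP$ has $2g+1$ zeros and degree at most $2g$, so it vanishes. Then
$P$ divides $X$, whence $X=0$ and every $\dot e$ is zero.
\end{proof}

Call a spectrum of genus at least $g$ {\em $\delta$-near} $\Sigma$ if its
first $2g+1$ endpoints are within $\delta$ of those of $\Sigma$ and its other
endpoints are within $\delta$ of $b_g$.

\begin{lemma}\label{lem:shadow}
Given $\Sigma$, $\epsilon>0$ and $T>0$, there is $\delta>0$ with the following
property. If $v$ is a finite-gap solution whose spectrum is $\delta$-near
$\Sigma$, then for every $(x_0,t_0)$ there is a $\theta$ with
\[
|v(x_0,t_0+t)-F(\theta+t\nu)|<\epsilon\qquad(0\le t\le T).
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v_n$ with $\delta\to0$, and after
translation $(x_0,t_0)=(0,0)$. By (F2) and (\ref{eq:kdv}), each derivative of
$v_n$ is bounded uniformly in $n$. A subsequence converges locally uniformly
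to a smooth bounded solution $v$. The spectrum of $v(\cdot,0)$ lies in
$\Sigma$ by strong resolvent convergence, and $v(\cdot,0)$ is reflectionless
on $\Sigma$ by (F1). Theorem \ref{th:im} and (F3) give
$v=F(\theta+x\rho+t\nu)$ for some $\theta$, a contradiction.
\end{proof}

\section{The repeated cell and the counterexample}\label{sec:main}

Fix $\Sigma$ and write $\e_i$ for the unit vectors. For $s>b_g$ set
\begin{equation}\label{eq:gd}
h(s)=2B^{-1}V(s),\qquad \Delta(s)=\e_g-h(s),\qquad
\gamma(s)=Z_1(s)-\tfrac12U\cdot h(s),
\end{equation}
where $V=(V_1,\ldots,V_g)$. These describe a soliton with eigenvalue $s$ on
the background $F$: its inverse width is $\gamma(s)$ and its phase shift is
$\Delta(s)$. We need three properties.
First, $\gamma(s)=\int_{b_g}^sdp>0$.
Second, $\gamma(s)$ and $\Delta(s)$ tend to $0$ as $s\downarrow b_g$, because
$2V(b_g)=B\e_g$.
Third, for $k\in\Z^g\setminus\{0\}$ the function $k\cdot\Delta(s)$ is not
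constant on any interval, since its derivative is a nonzero polynomial
divided by $\sqrt R$.

Fix points $b_g<s_1<\cdots<s_N<b_g+1$, and write $\gamma_j=\gamma(s_j)$ and
$\Delta_j=\Delta(s_j)$. Let $\Sigma(e)$ be a spectrum of genus $g$ whose
vector of endpoints $e$ is close to that of $\Sigma$. For
$r\in(0,\infty)^N$ and large $L$ consider
\[
\Sigma_L=\Sigma(e)\cup\bigcup_{j=1}^N[s_j-d_j,\,s_j+d_j],\qquad
d_j=\exp(-Lr_j).
\]
We mark the data of $\Sigma_L$ by the subscript $L$ and separate the first $g$
indices from the last $N$:
\[
B_L=\begin{pmatrix}B'&S\\{}^tS&B''\end{pmatrix},\qquad U_L=(U',U''),\qquad
\rho_L=(\rho',\rho''),
\]
and likewise for $W_L$ and $\nu_L$. Put $H=B'^{-1}S$ and $A=B''-{}^tS\,H$. Then
$B_L\rho_L=U_L$ reads
\begin{equation}\label{eq:block}
\rho'+H\rho''=B'^{-1}U',\qquad A\rho''=U''-{}^tH\,U',
\end{equation}
and the same relations hold between $\nu_L$ and $W_L$. For
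$\theta=(\theta',\theta'')\in\R^{g+N}$ set
\[
\hat\theta=\theta'+(\one\cdot\theta'')\,\e_g,\qquad\one=(1,\ldots,1).
\]
The map $\theta\mapsto(\hat\theta,\theta'')$ is an automorphism of the torus.

We first tune the bands so that all the new solitons repeat with exactly the
same period $L$, while the old spatial frequencies are kept. Below, $o(1)$ and
$O(1)$ refer to $L\to\infty$ with $N$ and the $s_j$ fixed.

\begin{lemma}\label{lem:tune}
For all large $L$ one can choose $e$ and $r$ so that
\begin{equation}\label{eq:res}
\hat\rho_L=\rho,\qquad \rho''=L^{-1}\one .
\end{equation}
With this choice $\Sigma(e)\to\Sigma$, $r_j\to\gamma_j$, and
\begin{equation}\label{eq:asy}
\begin{gathered}
(B',U',W',\bar u_L)\to(B,U,W,\bar u),\qquad H\e_j\to h(s_j),\\
A=2L\operatorname{diag}(r)+O(1),\qquad (A\rho'')_j\to2\gamma_j,\qquad
A\nu''=O(1).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $(e,r)$ range over a small closed ball whose centre consists of the
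endpoints of $\Sigma$ and $(\gamma_j)$. We first prove (\ref{eq:asy})
uniformly on this ball, with the limits taken to be the data of $\Sigma(e)$.

Off $\Sigma(e)\cup\{s_j\}$ we have
$\sqrt{R_L}\to\sqrt R\,\prod_j(s-s_j)$ locally uniformly. The last $g+N$
coefficients of each normalized differential solve a linear system given by
integrals over fixed loops. The limit system is nonsingular. Indeed, a
solution of its homogeneous form has no residues at the $s_j$. It is therefore
a holomorphic differential for $\Sigma(e)$ with zero $\alpha$-periods, and so
it is zero. Hence all the normalized differentials converge. The limits of
$\omega_1,\ldots,\omega_g,\Omega_1,\Omega_3$ have no residues at the $s_j$, so
they are the differentials of $\Sigma(e)$. This gives the convergence of
$B',U',W'$.

Let $f$ be one of the functions (\ref{eq:pot}) for $\Sigma_L$. Substitute
$s=s_j+\frac{d_j}2(z+z^{-1})$ and fix a small $\eta>0$. Then $f$ is harmonic
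for $1<|z|\le\eta/d_j$ and equals $f(s_j)$ on $|z|=1$. Its mean over
$|z|=\eta/d_j$ is $f(s_j)-\log(\eta/d_j)$ if $f=V_{g+j}$, and is $f(s_j)$
otherwise. This outer curve tends to the circle $|s-s_j|=\eta/2$, near which
$f$ converges. By the mean value property of the limit functions,
\[
S\e_j\to2V(s_j),\qquad U''_j\to2Z_1(s_j),\qquad W''_j\to2Z_3(s_j).
\]
We also get $B''=2L\operatorname{diag}(r)+O(1)$. The claims on $H$ and $A$ now
follow from (\ref{eq:gd}) and (\ref{eq:block}). In particular
$L\rho''_j\to\gamma(s_j)/r_j$. So $\rho''\to0$, and both $\rho'$ and
$\hat\rho_L$ tend to $\rho$. Hence $dp_L\to dp$ and $\bar u_L\to\bar u$.

Indicating the dependence on $e$, we have shown that the continuous maps
\[
(e,r)\longmapsto\bigl(\hat\rho_L,\,\nu(e),\,\bar u(e),\,L\rho''\bigr)
\]
converge uniformly to
$(e,r)\mapsto\bigl(\rho(e),\nu(e),\bar u(e),(\gamma(s_j;e)/r_j)_j\bigr)$.
This limit is a local diffeomorphism by lemma \ref{lem:coord}. Its value at
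the centre is $(\rho,\nu,\bar u,\one)$. By stability of the Brouwer degree,
for large $L$ the approximating maps take this value at points that tend to
the centre.
\end{proof}

From now on $\Sigma_L$ is tuned in this way. Completing the square in the
first $g$ summation variables of (\ref{eq:F}) gives
\begin{equation}\label{eq:rep}
\vartheta_{B_L}(\theta)=\sum_{m\in\Z^N}
e^{-\frac12(m-\theta'')\cdot A(m-\theta'')}\,
\vartheta_{B'}\bigl(\theta'+H(\theta''-m)\bigr).
\end{equation}
This is the tau function of the repeated cell on the old background. Its
ultradiscretization is
\[
\lim_{L\to\infty}L^{-1}\log\vartheta_{B_L}(\theta)
=-\min_{m\in\Z^N}\sum_{j=1}^N\gamma_j(m_j-\theta''_j)^2 .
\]
Up to a quadratic term, the right hand side is an ultradiscrete theta function
in the sense of \cite{KS}. The minimizer is the lattice point nearest to
$\theta''$. It jumps when some $\theta''_j$ crosses $\Z+\frac12$, that is,
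when a copy of the $j$th soliton is passed. Centring (\ref{eq:rep}) at the
minimizer yields the precise form of (\ref{eq:idea}).

\begin{lemma}\label{lem:ud}
Write $\theta''\equiv y \pmod{\Z^N}$ with $y\in[-\frac12,\frac12]^N$.
\begin{enumerate}
\item[(a)] Fix $T>0$. Suppose that $|y_j|\le\frac12-\frac1{2N}$ for all $j$
except at most one. Then for $|t|\le T$
\[
\Bigl|F_L(\theta+t\nu_L)-F\Bigl(\hat\theta-\sum_jy_j\Delta_j+t\nu\Bigr)\Bigr|
\le C\max_j\bigl(|\Delta_j|+\gamma_j\bigr)+o(1).
\]
Here $C$ depends only on $\Sigma$, and $o(1)$ is uniform in $\theta$ and $t$.
\item[(b)] If $\theta$ is fixed and all $|y_j|<\frac12$, then
$F_L(\theta)\to F(\hat\theta-\sum_jy_j\Delta_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By periodicity we may take $\theta''=y$. Let $D$ be the matrix with columns
$\e_g-H\e_j$, which tend to $\Delta_j$. Evaluate (\ref{eq:rep}) at
$\theta+x\rho_L+t\nu_L$ with $|x|\le1$, and factor out the term $m=0$. By
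(\ref{eq:block}) and the periodicity of $\vartheta_{B'}$, the result is
\begin{equation}\label{eq:three}
e^{-\frac12\tilde y\cdot A\tilde y}\ \vartheta_{B'}(\zeta)\
\sum_{m\in\Z^N}e^{\chi_m},
\end{equation}
where
\begin{gather*}
\tilde y=y+x\rho''+t\nu'',\qquad
\zeta=\hat\theta-Dy+B'^{-1}(xU'+tW'),\\
\chi_m=-\tfrac12m\cdot Am+m\cdot A\tilde y
+\log\vartheta_{B'}(\zeta+Dm)-\log\vartheta_{B'}(\zeta).
\end{gather*}
We obtain $F_L(\theta+t\nu_L)-\bar u_L$ by applying $2\partial_x^2\log$ to
(\ref{eq:three}) at $x=0$. The first factor contributes
$-2\rho''\cdot A\rho''=O(1/L)$. By (\ref{eq:asy}), the second contributes
$F(\hat\theta-\sum_jy_j\Delta_j+t\nu)-\bar u+o(1)$.

For the third factor, (\ref{eq:asy}) gives
\begin{equation}\label{eq:chi}
\chi_m=-L\sum_jr_jm_j(m_j-2y_j)+O(|m|^2),\qquad
|\partial_x\chi_m|+|\partial_x^2\chi_m|=O(|m|).
\end{equation}
In case (a), let $l$ be the exceptional index, or any index if there is none.
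Put $m^*=\e_l$ if $y_l\ge0$ and $m^*=-\e_l$ otherwise. For $j\ne l$ we have
$m_j(m_j-2y_j)\ge m_j^2/N$. The number $m_l(m_l-2y_l)$ is nonnegative, and it
is at least $m_l^2/2$ unless $m_l\in\{0,m^*_l\}$. Hence for large $L$
\[
\chi_m\le-cL|m|^2\qquad(m\ne0,m^*),
\]
with $c>0$ independent of $L$, $\theta$ and $t$. These terms, with two
derivatives in $x$, sum to $o(1)$. What remains is the one-soliton factor
$1+e^{\chi}$ with $\chi=\chi_{m^*}$. It satisfies
\[
|\partial_x^2\log(1+e^\chi)|\le|\partial_x^2\chi|+|\partial_x\chi|^2 .
\]
The derivatives of $\log\vartheta_B$ are bounded. So (\ref{eq:asy}) gives
$|\partial_x\chi|+|\partial^2_x\chi|\le2\gamma_l+C'|\Delta_l|+o(1)$, where $C'$
depends only on $\Sigma$. Since $\gamma$ and $\Delta$ are bounded on
$(b_g,b_g+1)$, this proves (a).

In case (b), (\ref{eq:chi}) gives $\chi_m\le-cL|m|^2$ for all $m\ne0$, with $c$
depending on $y$. So the third factor contributes $o(1)$.
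\end{proof}

Fix a dense subgroup $\M\subset\R$. Call a finite-gap solution
{\em admissible} if all components of $\rho$ lie in $\M$. It is then almost
periodic in $x$ with frequencies in $\M$. By lemma \ref{lem:coord}, the spectra
of admissible solutions are dense in every genus.

\begin{proposition}\label{pr:step}
Let $u$ be an admissible finite-gap solution with spectrum $\Sigma$, and let
$\epsilon,T>0$. There is an admissible finite-gap solution $\tilde u$, with
data $\tilde\Sigma,\tilde F,\tilde\nu$, such that
\begin{enumerate}
\item[(a)] $\tilde\Sigma$ is $\epsilon$-near $\Sigma$;
\item[(b)] $\sup\{|\tilde u(x,t)-u(x,t)| : x\in\R,\ |t|\le T\}<\epsilon$;
\item[(c)] the mean and the variance of $\tilde F$ differ from those of $F$ by
less than $\epsilon$;
\item[(d)] every Fourier coefficient of $\tilde F$ other than the mean has
modulus less than $\epsilon$;
\item[(e)] the components of $\tilde\nu$ are rationally independent.
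\end{enumerate}
\end{proposition}

\begin{proof}
Write $u=F(\theta_0+x\rho+t\nu)$ and
$F(\theta)=\sum_kc_ke^{2\pi ik\cdot\theta}$. Let $K$ be the finite set of
$k\ne0$ with $|c_k|\ge\epsilon/2$. Take $\eta<\min(\epsilon/2,1)$ positive and
so small that $(C+\sup|\nabla F|)\eta<\epsilon/2$, with $C$ from lemma
\ref{lem:ud}.

We choose the parameters in the following order. By the properties listed
after (\ref{eq:gd}), there is a compact interval $J\subset(b_g,b_g+\eta)$ of
positive length on which $|\Delta|+\gamma<\eta$ and
$k\cdot\Delta\notin\Z$ for all $k\in K$. Put
$\operatorname{sinc}z=\sin(\pi z)/(\pi z)$. There is then a $\beta<1$ with
\[
|\operatorname{sinc}(k\cdot\Delta(s)+n)|\le\beta\qquad
(s\in J,\ k\in K,\ n\in\Z).
\]
Choose $N$ with $\beta^N\max_k|c_k|<\epsilon/2$. Then choose
$s_1<\cdots<s_N$ in $J$ so close together that
$\sum_j|\Delta_j-\Delta_1|<\eta$. Finally let $L\to\infty$ through values with
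$1/L\in\M$, which is possible because $\M$ is dense.

Let $u_L$ be the solution with spectrum $\Sigma_L$ whose initial phase is
given by $\hat\theta=\theta_0$ and $\theta''_j=j/N$. By (\ref{eq:res}) we have
$\rho''=L^{-1}\one$ and $\rho'=\rho-(N/L)\e_g$, so $u_L$ is admissible. It
satisfies (a) for large $L$.

Again by (\ref{eq:res}), the phase of $u_L$ at $(x,0)$ is
\[
\hat\theta=\theta_0+x\rho,\qquad \theta''_j=\frac jN+\frac xL .
\]
So for every $x$ the numbers $y_j$ form, in some order, an arithmetic
progression with step $1/N$ in $[-\frac12,\frac12]$. Hence lemma
\ref{lem:ud}(a) applies, and $|\sum_jy_j|\le\frac12$. The latter gives
\[
\Bigl|\sum_jy_j\Delta_j\Bigr|
\le\frac12|\Delta_1|+\frac12\sum_j|\Delta_j-\Delta_1|<\eta .
\]
Therefore $|u_L-u|\le(C+\sup|\nabla F|)\eta+o(1)$ on $\R\times[-T,T]$, which
is (b).

The functions $F_L$ are uniformly bounded by (F2). By lemma \ref{lem:ud}(b)
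they converge in $L^2$ of the torus to
\[
F_\infty(\hat\theta,y)=F\Bigl(\hat\theta-\sum_jy_j\Delta_j\Bigr),\qquad
y\in(-\tfrac12,\tfrac12)^N .
\]
This function has the same mean and variance as $F$, which gives (c). Its
Fourier coefficient at $(k,n)\in\Z^g\times\Z^N$ is
\[
c_k\prod_{j=1}^N\operatorname{sinc}(k\cdot\Delta_j+n_j).
\]
This vanishes if $k=0$ and $n\neq0$. Its modulus is at most $\beta^N|c_k|$ if
$k\in K$, and at most $|c_k|$ for the other $k\ne0$. Both bounds are below
$\epsilon/2$. Convergence in $L^2$ implies uniform convergence of the Fourier
coefficients, so (d) holds for large $L$.

Fix such an $L$. By lemma \ref{lem:coord}, an arbitrarily small change of the
endpoints of $\Sigma_L$ achieves (e) and leaves $\rho_L$ unchanged. It changes
$\nu_L$ and $F_L$ arbitrarily little, the latter in the supremum norm. So
(a)--(d) survive.
\end{proof}

We now iterate. Let $u_0$ be an admissible finite-gap solution, let $T>0$, and
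let $0<\epsilon<\sigma_0^2$. The data of $u_n$ will carry the subscript $n$. By
(F4), the potentials without eigenvalues form an intersection of open sets
$O_1,O_2,\ldots$. Each of these contains all finite-gap potentials.

Put $\delta_0=\epsilon$. Given $u_{n-1}$ and $\delta_0,\ldots,\delta_{n-1}$, let
$u_n$ be obtained from $u_{n-1}$ by proposition \ref{pr:step}, with accuracy
$\epsilon_n=2^{-n}\min_{k<n}\delta_k$ and time $T+n$. Choose $T_n$ so large
that, for all $\theta$ and all $\lambda\in\R$,
\begin{equation}\label{eq:window}
\begin{split}
&\Bigl|\frac1{T_n}\int_0^{T_n}\bigl(F_n(\theta+t\nu_n)-\bar u_n\bigr)
e^{-i\lambda t}dt\Bigr|<\epsilon_n,\\
&\Bigl|\frac1{T_n}\int_0^{T_n}\bigl(F_n(\theta+t\nu_n)-\bar u_n\bigr)^2dt
-\sigma_n^2\Bigr|<\epsilon_n .
\end{split}
\end{equation}
The second bound is Weyl's equidistribution theorem, which applies by (e). For
the first, truncate the absolutely convergent Fourier series of
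$F_n-\bar u_n$. The finitely many frequencies $2\pi k\cdot\nu_n$ that remain
are distinct by (e), so $\lambda$ is close to at most one of them. Hence, as
$T_n\to\infty$, the upper limit of the supremum over $\theta$ and $\lambda$ is
at most the largest modulus of a coefficient. By (d) this is less than
$\epsilon_n$.

Next choose $\delta_n>0$ so small that the following hold.
\begin{enumerate}
\item[(1)] Lemma \ref{lem:shadow} holds for $\Sigma_n,\epsilon_n,T_n$ with
$\delta=\delta_n$.
\item[(2)] The closed ball of radius $\delta_n$ about $u_n(\cdot,0)$ lies in
$O_n$.
\item[(3)] Distinct endpoints of $\Sigma_n$ are more than $3\delta_n$ apart.
\end{enumerate}
This completes the $n$th step. Since $\sum_{m>n}\epsilon_m\le\delta_n$, every
$\Sigma_m$ with $m>n$ is $\delta_n$-near $\Sigma_n$.

By (b), the $u_n$ converge uniformly on every strip $\R\times[-t_1,t_1]$ to a
function $u$. All endpoints stay in a bounded interval, so (F2) and
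(\ref{eq:kdv}) bound each derivative of $u_n$ uniformly in $n$. Thus $u$ is a
smooth solution with bounded derivatives, and it is real analytic in $x$. As a
uniform limit, $u(\cdot,t)$ is almost periodic with frequencies in $\M$.

By uniform convergence, the spectrum of $u(\cdot,0)$ is the Hausdorff limit of
the $\Sigma_n$. By (3) it consists of a half-line, a sequence of disjoint
bands, and the single point at which they accumulate. By (F1), $u(\cdot,0)$ is
reflectionless with purely absolutely continuous spectrum in the interior of
the half-line and of each band. The rest of the spectrum is countable, so it
carries no singular continuous part. By (2), $u(\cdot,0)$ lies in every $O_n$
and so has no eigenvalues.

It remains to compute the time averages. By (c), $\bar u_n\to\bar u$ and
$\sigma_n^2\to\sigma^2\ge\sigma_0^2-\epsilon>0$. Fix $n$ and $(x,t_0)$. By (1),
for each $m>n$ the function $u_m(x,t_0+t)$ is within $\epsilon_n$ of some
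$F_n(\theta+t\nu_n)$ for $0\le t\le T_n$. It therefore satisfies
(\ref{eq:window}) with $C_1\epsilon_n$ in place of $\epsilon_n$, where $C_1$
depends only on the common bound of the solutions. Letting $m\to\infty$, we
get the same estimates for $u(x,\cdot)$ on every time interval of length
$T_n$. A long interval is a union of such intervals and a remainder shorter
than $T_n$. Let its length tend to infinity, and then let $n\to\infty$. This
gives (\ref{eq:goal}), uniformly in $x$, $\lambda$ and the starting time. We
have reached the main result.

\begin{theorem}\label{th:main}
Let $\M$ be any dense subgroup of $\R$. The KdV equation has a real solution
$u\in C^\infty(\R^2)$, bounded together with each of its derivatives, with the
following properties.
\begin{enumerate}
\item[(i)] For every $t$ the function $u(\cdot,t)$ is real analytic and almost
periodic with frequencies in $\M$.
\item[(ii)] The potential $u(\cdot,0)$ has purely absolutely continuous
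spectrum and is reflectionless on it.
\item[(iii)] There are constants $\bar u$ and $\sigma>0$ such that, as the
length of an interval $I$ tends to infinity,
\[
\frac1{|I|}\int_I\bigl(u(x,t)-\bar u\bigr)e^{-i\lambda t}dt\to0,\qquad
\frac1{|I|}\int_I\bigl(u(x,t)-\bar u\bigr)^2dt\to\sigma^2,
\]
uniformly in $x$, in $\lambda\in\R$ and in the position of $I$.
\end{enumerate}
In particular $t\mapsto u(x,t)$ is not almost periodic for any $x$. Every
admissible finite-gap solution is a limit of such solutions, uniformly on each
strip $\R\times[-T,T]$.
\end{theorem}

To see the failure of almost periodicity, let $f(t)$ be any trigonometric
polynomial. By (iii), the time average of $(u-\bar u)(u-f)$ is $\sigma^2$. Hence
\[
\liminf_{|I|\to\infty}\frac1{|I|}\int_I|u(x,t)-f(t)|\,dt
\ge\frac{\sigma^2}{\sup|u-\bar u|}>0,
\]
and the bound does not depend on $f$. So $u(x,\cdot)$ is not almost periodic in
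the sense of Bohr, Stepanov, Weyl or Besicovitch. By (F3), no other bounded
solution has the same initial datum.

\section{Discussion}\label{sec:disc}

The choice $\M=\Z[\frac12]$ gives limit periodic counterexamples. The choice
$\M=\Z+\sqrt2\,\Z$ gives quasi-periodic ones with two Diophantine frequencies.
The solutions can also be made arbitrarily small. Start from an admissible
solution of genus one whose three endpoints are close to $0$, take $\epsilon$
small, and apply the bound in (F2).

The different behaviour in $x$ and $t$ comes from (\ref{eq:res}). Its
counterpart in the periodic box-ball system is the relation
$A{\bf h}_1=L{\bf h}_1$ of \cite{KS}, which says that a spatial shift moves all
solitons of the cell around the ring together. A spatial shift therefore
preserves their equal spacing, and their phase shifts keep cancelling. The
time evolution moves them independently, and the cancellation is lost.

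Theorem \ref{th:main} is compatible with the small data theorem of \cite{BDGL}.
There the datum is analytic as a function on the torus. Our quasi-periodic data
are analytic in $x$, but the construction gives only continuity on the torus.
Thus we do not decide the conjecture for large data that are analytic on the
torus, such as $\cos x+\cos\sqrt2\,x$. We expect the method to apply to the Toda
lattice and the defocusing nonlinear Schr\"odinger equation, but we have not
proved this.

\end{document}
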